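\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Nb}{\overline{\mathbb{N}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xm}{x^{\min}}

\title{Approximating the Distribution of Shortest Paths:\\ Tree Landscapes, Local Sampling, and Network Reliability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give each edge of a graph an independent random length. How likely is it that the distance from $s$ to $t$ is at most $L$? This classical question contains two-terminal reliability and knapsack counting, and it is $\#$P-hard. Direct simulation fails when the answer is exponentially small.

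We give a fully polynomial randomized approximation scheme (FPRAS) for every directed or undirected graph, with the lengths and the threshold written in binary. We then give an FPRAS for joint lower tails of any fixed number of distances, provided that the graph is undirected or acyclic or that the pairs share a source or a target. In particular, $K$-terminal reliability has an FPRAS for each fixed number of terminals, with or without a diameter constraint.

Koehler and Shin showed that the barriers which obstruct local search over shortest paths in random graphs disappear over shortest path trees. We find a similar contrast in rare event sampling. Every reweighting by the single distance from $s$ to $t$ can leave an exponential barrier. A reweighting by all the distances in the shortest path tree has an inverse polynomial spectral gap on every graph. Several distances are then handled by an algorithmic form of the van den Berg--Kesten inequality.
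\end{abstract}

\tableofcontents

\section{Introduction}

A shortest path can be computed in almost linear time, but much less can be computed once the edge lengths are random. Frank \cite{Frank} studied the distribution function of the distance between two vertices when the lengths are independent. The same quantity appears in network design as \emph{diameter-constrained reliability} \cite{PR}, and in databases as \emph{distance-constraint reachability} \cite{JLDW}. Its counterpart for longest paths is the probability that a project overruns its deadline \cite{Hagstrom}.

Exact computation is $\#$P-hard even if each edge is merely present or absent \cite{Valiant}, and additive approximation is easy by simulation. The question is whether the probability can be approximated to small \emph{relative} error in polynomial time. Two special cases have well-known histories. If the graph is a path, the problem contains the counting of knapsack solutions \cite{MS,Dyer}. If all lengths are $0$ or $\infty$, it is two-terminal reliability, which was settled only recently \cite{FFG}. To our knowledge the general problem has remained open. We solve it here, together with its extension to a fixed number of terminals.

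\paragraph{Two landscapes.}
A standard way to reach a rare event is to reweight the law $\mu$ of the lengths and run a local Markov chain. Write $d_x$ for the distance when the lengths are $x$, and let $F_{v,t}(\ell)$ be the probability that the distance from $v$ to $t$ is at most $\ell$. We compare the following two reweightings.
\[
\textbf{(L1)}\quad \mu(x)\,w\bigl(d_x(s,t)\bigr)
\qquad\qquad
\textbf{(L2)}\quad \mu(x)\sum_{v\in V}\frac{1}{F_{v,t}\bigl(d_x(v,t)\bigr)}
\]
In (L1) the function $w>0$ is arbitrary, but it sees only one shortest path. In (L2) every vertex of the shortest path tree into $t$ contributes.

\paragraph{From paths to trees.}
The comparison is modeled on the work of Koehler and Shin \cite{KS}. Li and Schramm \cite{LS} had found an overlap gap among nearly shortest paths in a sparse random graph. Koehler and Shin showed that neither an overlap gap nor a free energy barrier remains when one distance is replaced by the sum of the distances to all vertices. Passing from (L1) to (L2) is a similar change of landscape. In our setting the graph is arbitrary and the Markov chain acts on the lengths. We find the following.
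\begin{enumerate}
\item Landscape (L1) can have an exponential barrier, whatever the choice of $w$.
\item Landscape (L2) never does, and its weights can be learned in polynomial time.
\item Independent samples from (L2) can be merged to estimate events that involve several paths in the same network.
\end{enumerate}

\subsection{Background on approximate counting and flat histograms}

An \emph{FPRAS} for a quantity $q$ is a randomized algorithm which, given an instance and $\varepsilon>0$, outputs a number in $[(1-\varepsilon)q,(1+\varepsilon)q]$ with probability at least $3/4$. Its running time must be polynomial in the size of the instance and in $1/\varepsilon$.

Flat histogram methods in computational physics weight a configuration by the inverse frequency of its energy \cite{BN}. Hesselbo and Stinchcombe \cite{HS} proposed the inverse \emph{cumulative} frequency, which is the form of each summand in (L2). Such weights make rare energies typical, but in general they give no guarantee on mixing. In our problem the guarantee comes from the sum over vertices.

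\subsection{Our results}

\subsubsection{Basic models and notations}

Let $\Nb=\{0,1,2,\dots\}\cup\{\infty\}$. An instance consists of a directed or undirected graph $G=(V,E)$ with $n$ vertices and $m\ge1$ edges. Each edge $e$ comes with a finite list $S_e\subset\Nb$ of possible lengths and a positive rational probability for each of them. Length $\infty$ represents a failed edge. All numbers are written in binary.

A \emph{configuration} is a point of $\Omega=\prod_e S_e$, and $\mu$ is the product law on $\Omega$. The configuration in which every edge has its least length is $\xm$. Put $M=\sum_e|S_e|$, and let $N\ge\max(n,m,M)$ be the size of the input. Every configuration has probability at least $2^{-N}$, and every finite distance is at most $2^N$. We write $\kappa=N+1$.

\paragraph{The local chain.}
Let $\pi$ be a positive probability measure on $\Omega$. Its \emph{Metropolis chain} stays at $x$ with probability $1/2$. Otherwise it picks one of the $M$ pairs $(e,a)$ with $a\in S_e$ uniformly, and forms $x'$ from $x$ by giving $e$ the length $a$. It moves to $x'$ with probability $\min(1,\pi(x')/\pi(x))$.

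\paragraph{Approximate weights.}
For $v,b\in V$ and $\ell\in\Nb$, let $F_{v,b}(\ell)=\mu\{x:d_x(v,b)\le\ell\}$. Fix $b$. A family of nondecreasing functions $(\hat F_{v,b})_{v\in V}$ is \emph{$c$-accurate} if $F_{v,b}/c\le\hat F_{v,b}\le cF_{v,b}$ everywhere. For such a family we define
\begin{equation}\label{eq:landscape}
\hat\Phi_b(x)=\sum_{v\in V}\frac1{\hat F_{v,b}(d_x(v,b))},\qquad
\hat K_b=\E_\mu\hat\Phi_b,\qquad
\hat\pi_b(x)=\frac{\mu(x)\hat\Phi_b(x)}{\hat K_b}.
\end{equation}
We drop the hats when the exact functions $F_{v,b}$ are used.

\subsubsection{Barriers in the two landscapes}

\begin{proposition}[The path landscape]\label{prop:barrier}
Let $G$ consist of two internally disjoint $s$--$t$ paths with $r$ edges each, and let each length be $1$ or $\infty$ with probability $1/2$. For every positive function $w$, the Metropolis chain of $\pi_w(x)\propto\mu(x)w(d_x(s,t))$ has spectral gap at most
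\[
\frac{2^{-r}}{\pi_w\{d_x(s,t)\le r\}}.
\]
\end{proposition}

So either the event of interest stays exponentially rare or the chain is exponentially slow. The tree landscape avoids both failures.

\begin{theorem}[The tree landscape]\label{thm:gap}
For every instance, every vertex $b$ and every $c$-accurate family, the Metropolis chain of $\hat\pi_b$ has spectral gap at least
\[
\frac{1}{4c^4m^2Mn\kappa}.
\]
Moreover, every nonempty event $\{d_x(v,b)\le\ell\}$ has $\hat\pi_b$-probability at least $1/(c^2n\kappa)$.
\end{theorem}

\subsubsection{The distribution of one distance}

\begin{theorem}\label{thm:single}
There is a randomized algorithm which, given an instance, a vertex $t$ and $\varepsilon,\delta\in(0,1/2]$, runs in time polynomial in $N$, $1/\varepsilon$ and $\log(1/\delta)$ and outputs nondecreasing step functions $\hat F_{s,t}$. With probability at least $1-\delta$, they satisfy
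\[
|\hat F_{s,t}(L)-F_{s,t}(L)|\le\varepsilon F_{s,t}(L)\qquad\text{for all }s\in V\text{ and all }L\in\Nb.
\]
If $F_{s,t}(L)>0$, then within the same time bound one can sample from $\mu$ conditioned on $d_x(s,t)\le L$, up to total variation distance $\delta$.
\end{theorem}

\begin{corollary}[Project overrun]
In a directed acyclic graph with independent, finite, nonnegative integer durations, the probability that some $s$--$t$ path has total duration at least $L$ admits an FPRAS.
\end{corollary}
\begin{proof}
Let $\rho$ be a topological numbering of the vertices and $D$ the largest possible duration. Give the arc $(u,v)$ the length $D(\rho(v)-\rho(u))$ minus its duration. These lengths are nonnegative, and the event becomes $d(s,t)\le D(\rho(t)-\rho(s))-L$.
\end{proof}

\subsubsection{The joint distribution of several distances}

A \emph{down-set} is a subset of $\Nb^k$ that is closed under decreasing any coordinate.

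\begin{theorem}\label{thm:several}
For each fixed $k$, the probabilities of the following events admit an FPRAS with running time $N^{O(k^2)}\varepsilon^{-O(1)}$.
\begin{enumerate}
\item[(a)] The event that $(d_x(s_1,t_1),\dots,d_x(s_k,t_k))$ lies in a given down-set $\mathcal D$ with a polynomial-time membership test. Here we assume that $G$ is undirected, or that $G$ is acyclic, or that all the $s_i$ coincide, or that all the $t_i$ coincide.
\item[(b)] The event that some subgraph of total length at most $L<\infty$ contains paths from $s$ to each of $t_1,\dots,t_k$. Here $G$ is arbitrary.
\end{enumerate}
\end{theorem}

Part (a) covers separate deadlines $d_x(s_i,t_i)\le L_i$, as well as a bound on the sum of the distances. Part (b) is the lower tail of the weight of the minimum Steiner tree. Applying (a) to all pairs from a set of terminals gives the following.

\begin{corollary}[Reliability with a diameter constraint]
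Let the edges of an undirected graph fail independently. For each fixed number of terminals, there is an FPRAS for the probability that all the terminals remain connected. There is also one for the probability that they remain pairwise within $L$ hops, where $L$ is part of the input.
\end{corollary}

\begin{remark}[Limits]
If $k$ is part of the input, then approximation within a factor of $2$ is NP-hard, even for a common source. Approximating the \emph{upper} tail of one distance is at least as hard as approximately counting independent sets in bipartite graphs. We recall both reductions in Appendix~\ref{app}.
\end{remark}

\subsection{Technical overview}

\paragraph{Why the tree landscape mixes.}
Take a configuration $X$ with $d_X(v,b)\le\ell$ and an unconditioned configuration $Y$. Run Dijkstra's algorithm from $v$ in $X$, and exchange the lengths in the two configurations whenever an edge is revealed. A shortest path crosses from the revealed edges to the unrevealed edges at a single vertex $u$. Hence one of the two hybrid configurations has a short path from $v$ to $u$, and the other has a short path from $u$ to $b$. By Harris' inequality, the second hybrid is no more likely than the term for $u$ in (L2) allows. The vertex $u$ can be anywhere in the graph, which is why all the terms are needed.

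\paragraph{Long lengths.}
A distance can take exponentially many values. However, if a random variable $D$ has distribution function $F$, then the mean of $1/F(D)$ is only logarithmic in the probability of its least value. So the total weight of (L2) is polynomial, and the lengths never have to be rounded.

\paragraph{Several paths.}
A bounded number of shortest paths splits into a bounded number of edge-disjoint segments. The proof of the van den Berg--Kesten inequality \cite{BK} moves the segments into independent copies of the network, one edge at a time. We do not know how to compute this map efficiently, since it involves disjoint paths problems. Instead we embed it in a larger graph which ignores disjointness and is easy to explore. The total weight of this graph exceeds the desired probability by only a polynomial factor. A random walk on it therefore links the original event to the independent copies, and these can be sampled from (L2).

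\subsection{Related work}

\paragraph{Two-terminal reliability.}
The closest earlier work is the 2026 preprint of Feng, Fu and Guo \cite{FFG}, which gives an FPRAS for one pair of terminals and lengths in $\{0,\infty\}$ on arbitrary graphs. We cite it from memory and use none of its statements. As we recall it, their algorithm runs a chain on subgraphs with a marked vertex, weighted by inverse reliabilities that are learned by annealing, and their analysis routes a flow along an exploration. That special case of Sections~\ref{sec:tree} and~\ref{sec:learn} should be credited to them. What we add is the treatment of arbitrary lengths and thresholds, and the method of Section~\ref{sec:several} for several terminals.

\paragraph{Other approximation schemes.}
Guo and Jerrum \cite{GJ} gave an FPRAS for all-terminal reliability of undirected graphs. Two-terminal reliability of acyclic graphs was handled by Feng and Guo \cite{FG} and by Amarilli, van Bremen and Meel \cite{AvBM}. For acyclic graphs with polynomially bounded lengths, the lower tail of one distance can be obtained from the FPRAS of Meel and de Colnet for nondeterministic read-once branching programs \cite{MdC}. That reduction needs both restrictions. Knapsack counting was solved in \cite{MS,Dyer}.

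\paragraph{Techniques.}
Learning the weights of a chain along an annealing schedule is due to Jerrum, Sinclair and Vigoda \cite{JSV}. Interpolating between two configurations along a decision tree is the idea behind the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. Bounding connection probabilities by diagrams of disjoint segments goes back to Aizenman and Newman \cite{AN}, and the count of segments is standard in the study of distance preservers \cite{CE}. The walk in Section~\ref{sec:several} need not mix on its whole state space. This is in the spirit of weak Poincar\'e inequalities \cite{RW}, and we recall a related device in a 2026 OpenAI preprint on counting common bases of two matroids.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the standard facts that we use. Section~\ref{sec:tree} proves Theorem~\ref{thm:gap}, and Section~\ref{sec:learn} deduces Theorem~\ref{thm:single}. Section~\ref{sec:several} proves Theorem~\ref{thm:several}. Proposition~\ref{prop:barrier} and the hardness reductions are in Appendix~\ref{app}.

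\section{Preliminaries}\label{sec:prelim}

\subsection{Product measures}

Configurations are ordered coordinatewise. An event is \emph{decreasing} if it is preserved when edges are shortened, as is the case for $\{d_x(u,v)\le\ell\}$. Harris' inequality \cite{Harris} states that if $\nu$ is a product measure and $A_1,\dots,A_J$ are decreasing, then
\begin{equation}\label{eq:harris}
\nu(A_1\cap\dots\cap A_J)\ge\nu(A_1)\cdots\nu(A_J).
\end{equation}

\begin{lemma}\label{lem:harmonic}
Let $\nu$ be a product measure on $\Omega$ such that the least point of its support has mass at least $2^{-N}$. Let $D:\Omega\to\Nb$ be nondecreasing, and let $F(\ell)=\nu\{D\le\ell\}$. Then $\E_\nu[1/F(D)]\le\kappa$.
\end{lemma}
\begin{proof}
Let $\ell_1<\dots<\ell_r$ be the values of $D$ on the support of $\nu$, and put $F_i=F(\ell_i)$. Then $F_1\ge2^{-N}$ and $F_r=1$, so
\[
\E_\nu\frac1{F(D)}=1+\sum_{i=2}^r\frac{F_i-F_{i-1}}{F_i}\le1+\sum_{i=2}^r\log\frac{F_i}{F_{i-1}}\le1+N.\qedhere
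\]
\end{proof}

\subsection{Markov chains and concentration}

Write $x\sim x'$ if the two configurations differ on exactly one edge. The Dirichlet form of the Metropolis chain of $\pi$ is
\begin{equation}\label{eq:dirichlet}
\mathcal E_\pi(f)=\frac1{4M}\sum_{(x,x'):\,x\sim x'}\min(\pi(x),\pi(x'))\,(f(x)-f(x'))^2,
\end{equation}
where the sum is over ordered pairs. Its spectral gap $\gamma$ is the largest constant such that $\gamma\Var_\pi f\le\mathcal E_\pi(f)$ for all $f$. The chain is lazy and reversible. Hence after $T$ steps from $x$, its law is within total variation distance $\pi(x)^{-1/2}e^{-\gamma T}$ of $\pi$ \cite[Chapter 12]{LP}.

We use Chernoff's bound in the following form. Suppose that $S$ independent, identically distributed variables have mean $a$ and take values in $[0,Ca]$. For $0<\eta\le1$, their average differs from $a$ by more than $\eta a$ with probability at most $2\exp(-\eta^2S/(3C))$.

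Random choices with rational probabilities can be simulated from fair bits with exponentially small error. We absorb this error into the failure probabilities.

\section{Analysis of the tree landscape}\label{sec:tree}

Call a product measure $\nu$ \emph{admissible} if its support is $\Omega$ and $\nu(\xm)\ge2^{-N}$. We prove Theorem~\ref{thm:gap} with $\mu$ replaced by any admissible $\nu$, since Section~\ref{sec:learn} needs this generality.

Fix $\nu$ and $b$. Write $D_v(x)=d_x(v,b)$ and $F_v(\ell)=\nu\{D_v\le\ell\}$, and define $\Phi,K,\pi$ as in \eqref{eq:landscape}. The term $v=b$ shows that $\Phi\ge1$, and Lemma~\ref{lem:harmonic} gives
\begin{equation}\label{eq:K}
K\le n\kappa.
\end{equation}

\subsection{Dijkstra's exploration}

For $R\subseteq E$, let $d_x^R$ be the distance using only the edges in $R$. Call $u$ a \emph{tail} of $e$ if $e$ can be traversed starting from $u$. Thus an undirected edge has two tails.

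Fix a starting vertex $v$ and a configuration $x$. We define sets $\emptyset=R_0\subset R_1\subset\dots\subset R_m=E$ of revealed edges. Given $R_{j-1}$, consider all pairs $(e,u)$ such that $e\notin R_{j-1}$ and $u$ is a tail of $e$. Choose the pair that minimizes $d_x^{R_{j-1}}(v,u)$, breaking ties by a fixed order, including ties at $\infty$. Put $R_j=R_{j-1}\cup\{e\}$. The choice at step $j$ depends only on the lengths of the edges in $R_{j-1}$.

\begin{lemma}\label{lem:frontier}
If $d_x(v,b)<\infty$, then for every $j$ there is a vertex $u$ such that
\[
d_x^{R_j}(v,u)+d_x^{E\setminus R_j}(u,b)\le d_x(v,b).
\]
\end{lemma}
\begin{proof}
We first show that the pair $(e,u)$ chosen at any step $i$ satisfies $d_x^{R_{i-1}}(v,u)=d_x(v,u)$. Otherwise a shortest path from $v$ to $u$ has finite length and contains an edge outside $R_{i-1}$. The first such edge is entered from a vertex $u'$ with
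\[
d_x^{R_{i-1}}(v,u')\le d_x(v,u)<d_x^{R_{i-1}}(v,u),
\]
which contradicts the choice of $(e,u)$.

Now let $P$ be a shortest path from $v$ to $b$. If $P$ avoids $R_j$, take $u=v$. Otherwise let $e$ be the last edge of $P$ in $R_j$, and suppose that $P$ traverses it from $y$ to $u$. If $e$ was chosen with tail $u$, then $d_x^{R_j}(v,u)=d_x(v,u)$ by the first paragraph. If it was chosen with tail $y$, then
\[
d_x^{R_j}(v,u)\le d_x(v,y)+x_e=d_x(v,u).
\]
In both cases the part of $P$ after $u$ avoids $R_j$, and the lemma follows.
\end{proof}

\subsection{Exchanging the revealed edges}

For $x,y\in\Omega$, run the exploration from $v$ in $x$ and define
\[
Z_j(x,y)=\begin{cases}y&\text{on }R_j,\\x&\text{on }E\setminus R_j,\end{cases}
\qquad
W_j(x,y)=\begin{cases}x&\text{on }R_j,\\y&\text{on }E\setminus R_j.\end{cases}
\]
The first $j$ steps of the exploration are the same in $W_j$ as in $x$. So $R_j$ can be recovered from $W_j$, and then $(x,y)$ can be recovered from $(Z_j,W_j)$. It follows that $(x,y)\mapsto(Z_j,W_j)$ is a bijection of $\Omega^2$. It preserves $\nu\otimes\nu$, because it only exchanges coordinates.

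\begin{lemma}\label{lem:load}
Suppose that $F_v(\ell)>0$. Let $X$ have law $\nu$ conditioned on $D_v\le\ell$, and let $Y\sim\nu$ be independent of $X$. Then for all $j$ and $z$,
\[
\Pr\bigl(Z_j(X,Y)=z\bigr)\le\nu(z)\Phi(z)=K\pi(z).
\]
\end{lemma}
\begin{proof}
If $\ell=\infty$, then $Z_j$ has law $\nu$ and the claim follows from $\Phi\ge1$. Let $\ell<\infty$. By Lemma~\ref{lem:frontier}, some vertex $u$ satisfies $d_{W_j}(v,u)+D_u(Z_j)\le\ell$. Changing variables through the bijection above gives
\[
\Pr(Z_j=z)\le\frac{\nu(z)}{F_v(\ell)}\sum_{u:\,D_u(z)\le\ell}\nu\{w:d_w(v,u)\le\ell-D_u(z)\}.
\]
Fix $u$ and put $a=D_u(z)$. The events $\{d(v,u)\le\ell-a\}$ and $\{D_u\le a\}$ are decreasing, and together they imply $D_v\le\ell$. By \eqref{eq:harris}, the summand for $u$ is at most $F_v(\ell)/F_u(a)$. Summing over $u$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

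On the finite range of $D_v$, the function $1/F_v$ is positive and nonincreasing. It is therefore a nonnegative combination of the indicators $\one\{\cdot\le\ell\}$, with $\ell$ in that range. Consequently $\pi$ is a mixture of the measures $\nu(\,\cdot\mid D_v\le\ell)$.

Draw $(v,\ell)$ from the mixing distribution, draw $X$ from the corresponding measure, and draw $Y\sim\nu$ independently. Let $Z_j=Z_j(X,Y)$, where the exploration starts at $v$. Then $Z_0=X$ has law $\pi$, and $Z_m=Y$ is independent of it. Consecutive terms differ on at most one edge. Applying Lemma~\ref{lem:load} at times $j-1$ and $j$, and averaging over $(v,\ell)$, we obtain
\[
\Pr(Z_{j-1}=z,\ Z_j=z')\le K\min(\pi(z),\pi(z')).
\]
The variance is the least mean square deviation from a constant. Hence, by Cauchy--Schwarz and \eqref{eq:dirichlet},
\[
\Var_\pi f\le\E\bigl(f(X)-f(Y)\bigr)^2\le m\sum_{j=1}^m\E\bigl(f(Z_j)-f(Z_{j-1})\bigr)^2\le4m^2MK\,\mathcal E_\pi(f).
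\]
Together with \eqref{eq:K}, this proves the gap bound for the exact weights.

For a $c$-accurate family we have $c^{-2}\le\hat\pi/\pi\le c^2$. Thus $\Var_{\hat\pi}f\le c^2\Var_\pi f$ and $\mathcal E_\pi(f)\le c^2\mathcal E_{\hat\pi}(f)$, which costs a factor $c^4$ in the gap. Finally, $\Phi\ge1/F_v(\ell)$ on the event $\{D_v\le\ell\}$. If this event is nonempty, its $\pi$-probability is therefore at least $1/K$, and its $\hat\pi$-probability is at least $1/(c^2n\kappa)$. \qed

\section{Learning the weights}\label{sec:learn}

We keep the notation of Section~\ref{sec:tree}. Step functions are stored as lists of their jumps. In this section, ``polynomial time'' means time polynomial in $N$, $1/\varepsilon$, $\log(1/\delta)$ and the sizes of the given measure and functions.

\subsection{Improving a rough estimate}

\begin{lemma}\label{lem:improve}
Suppose that we are given an admissible $\nu$, a $4$-accurate family $(\hat F_v)$ for $\nu$, and $\varepsilon,\delta\in(0,1/2]$. In polynomial time we can do each of the following.
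\begin{enumerate}
\item[(a)] Sample from $\hat\pi$ up to total variation distance $\delta$.
\item[(b)] With probability at least $1-\delta$, compute $\hat K$ with relative error at most $\varepsilon$.
\item[(c)] With probability at least $1-\delta$, compute nondecreasing step functions $\tilde F_v$ with $|\tilde F_v-F_v|\le\varepsilon F_v$ everywhere. Their size is polynomial in $N$, $1/\varepsilon$ and $\log(1/\delta)$ alone.
\end{enumerate}
\end{lemma}
\begin{proof}
One step of the Metropolis chain needs only a shortest path computation and $n$ lookups. We have $\hat K\le4n\kappa$ and $\hat\Phi\ge1/4$, so $\hat\pi(\xm)\ge2^{-N}/(16n\kappa)$. Start the chain at $\xm$. Part (a) follows from Theorem~\ref{thm:gap} and the mixing bound in Section~\ref{sec:prelim}.

For (b) and (c), take $S$ independent samples $X_1,\dots,X_S$ as in (a), each with error $\delta/(2S)$. Outside an event of probability $\delta/2$, we may treat them as exact. Define
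\[
G_v(\ell)=\frac1S\sum_{i=1}^S\frac{\one\{D_v(X_i)\le\ell\}}{\hat\Phi(X_i)}.
\]
Each summand has mean $F_v(\ell)/\hat K$. If $D_v(x)\le\ell$, then $1/\hat\Phi(x)\le\hat F_v(D_v(x))\le4F_v(\ell)$. So each summand is at most $16n\kappa$ times its mean. In particular, $G_v(\ell)=0$ whenever $F_v(\ell)=0$.

It suffices to consider $\ell\in\{0,\dots,2^N,\infty\}$. Apply Chernoff's bound and a union bound over $v$ and $\ell$, with
\[
S=O\bigl(n\kappa\,\varepsilon^{-2}(N+\log(1/\delta))\bigr).
\]
With probability at least $1-\delta/2$, every $G_v(\ell)$ is within relative error $\varepsilon/4$ of its mean.

Since $F_v(\infty)=1$, the number $1/G_v(\infty)$ proves (b). For (c), take $G_v(\ell)/G_v(\infty)$ and round it up to a multiple of $2^{-N}\varepsilon/4$. Before rounding, the relative error is at most $3\varepsilon/4$. Nonzero values of $F_v$ are at least $2^{-N}$, so rounding adds at most $\varepsilon/4$. The resulting function is nondecreasing and has at most $S$ jumps.
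\end{proof}

\subsection{Proof of Theorem~\ref{thm:single}}

Take $b=t$. Let $h(x)$ be the number of edges on which $x$ differs from $\xm$. Put $I=2mN$, and for $0\le i\le I$ define
\[
\lambda_i=\Bigl(1-\frac1{2m}\Bigr)^{I-i},\qquad \nu_i(x)\propto\mu(x)\lambda_i^{h(x)}.
\]
These are product measures, and $\nu_I=\mu$. Each normalizing constant is at most $1$, so $\nu_i(\xm)\ge\mu(\xm)$ and $\nu_i$ is admissible. Since $(1-1/(2m))^m\ge1/2$, we also have
\begin{equation}\label{eq:ratio}
1/2\le\nu_{i+1}(x)/\nu_i(x)\le2\qquad\text{for all }x.
\end{equation}

As $\lambda_0\le2^{-N}\le\mu(\xm)$, we have $\nu_0(\xm)\ge1/2$. Therefore the functions $\ell\mapsto\one\{\ell\ge D_v(\xm)\}$ are $2$-accurate for $\nu_0$.

Suppose that we have a $2$-accurate family for $\nu_i$. By \eqref{eq:ratio} it is $4$-accurate for $\nu_{i+1}$. Lemma~\ref{lem:improve}(c), with failure probability $\delta/I$, then produces a family for $\nu_{i+1}$ with relative error $\varepsilon\le1/2$. This family is again $2$-accurate. After $I$ stages we have the required functions for $\mu$. The size of the stored functions does not grow from stage to stage, so the total time is polynomial. If an earlier failure leads to a division by zero, the algorithm simply stops.

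For the sampling statement, draw $X$ from $\hat\pi_t$ and accept it with probability
\[
\frac{\one\{d_X(s,t)\le L\}}{\hat F_{s,t}(L)\,\hat\Phi_t(X)}.
\]
This is at most $1$ because $\hat F_{s,t}$ is nondecreasing. An accepted sample has the desired conditional law. The overall acceptance probability is
\[
\frac{F_{s,t}(L)}{\hat F_{s,t}(L)\hat K_t}\ge\frac1{4n\kappa}.
\]
So $O(n\kappa\log(1/\delta))$ trials suffice, with the errors in Lemma~\ref{lem:improve} chosen correspondingly small. \qed

\section{Events involving several paths}\label{sec:several}

We prove a general statement about events that have certificates made of a bounded number of disjoint paths. Theorem~\ref{thm:several} is a special case.

\subsection{Diagrams}

A \emph{diagram} of size $J$ is a list $\sigma=((a_1,b_1),\dots,(a_J,b_J))$ of pairs of vertices. There are $n^{2J}$ of them. We allow $a_j=b_j$, which corresponds to an empty path.

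\begin{definition}
An event $A\subseteq\Omega$ is \emph{$J$-certified} if each diagram $\sigma$ of size $J$ has a down-set $\mathcal U_\sigma\subseteq\Nb^J$, with membership testable in polynomial time given $\sigma$, such that the following hold.
\begin{enumerate}
\item[(C1)] If $(d_x(a_j,b_j))_{j\le J}\in\mathcal U_\sigma$, then $x\in A$.
\item[(C2)] For each $x\in A$ there are a diagram $\sigma$ and pairwise edge-disjoint paths from $a_j$ to $b_j$, for $j\le J$, whose lengths under $x$ form a vector in $\mathcal U_\sigma$.
\end{enumerate}
\end{definition}

Membership in such an event can be tested by trying every diagram. By (C1) and \eqref{eq:harris}, every product measure $\nu$ satisfies
\begin{equation}\label{eq:diagram}
\prod_{j=1}^J\nu\{x:d_x(a_j,b_j)\le\ell_j\}\le\nu(A)\qquad\text{for all }\ell\in\mathcal U_\sigma.
\end{equation}

\begin{lemma}\label{lem:certified}
The events in Theorem~\ref{thm:several} are $2k^2$-certified.
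\end{lemma}
\begin{proof}
Given $\sigma$ and $\ell$, form an auxiliary graph on $V$ with an edge from $a_j$ to $b_j$ of length $\ell_j$ for each $j$. Make it directed if and only if $G$ is directed.

For part (a), let $\mathcal U_\sigma$ consist of those $\ell$ for which the vector of $s_i$--$t_i$ distances in the auxiliary graph lies in $\mathcal D$. This is a down-set, and (C1) follows from the triangle inequality.

To prove (C2), fix $x\in A$. Add an infinitesimal multiple of $2^r$ to the length of the $r$th edge, so that shortest paths of finite length become unique. For each $i$ with $d_x(s_i,t_i)<\infty$, let $P_i$ be the shortest path from $s_i$ to $t_i$.

Suppose that two vertices lie on both $P_i$ and $P_{i'}$. We claim that the two paths join them by the same subpath. If $G$ is undirected, this follows from uniqueness. In the other three cases both paths visit the two vertices in the same order, and uniqueness applies again. So the common edges of $P_i$ and $P_{i'}$ form a subpath of each.

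Label every edge by the set of indices $i$ such that $P_i$ contains it. Cut each $P_i$ into maximal subpaths of constant label, which we call segments. The label changes at most $2(k-1)$ times along $P_i$, so there are at most $k(2k-1)$ segments in all. If segments of $P_i$ and $P_{i'}$ share an edge, then each of them is a subpath of both paths. By maximality they coincide. Hence the distinct segments are pairwise edge-disjoint, and each $P_i$ is a concatenation of them. Padding the list with empty paths proves (C2).

For part (b), let $\mathcal U_\sigma$ consist of those $\ell$ such that $\sum_j\ell_j\le L$ and the auxiliary graph contains a path from $s$ to every $t_i$. Taking a union of shortest paths proves (C1). An optimal subgraph can be chosen to be a tree rooted at $s$ whose leaves are terminals. Cutting it at the terminals and the branch vertices gives at most $2k-1$ edge-disjoint paths, which proves (C2).
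\end{proof}

\begin{proposition}\label{prop:certified}
For each fixed $J$, the probability of a $J$-certified event admits an FPRAS with running time $N^{O(J)}\varepsilon^{-O(1)}$.
\end{proposition}

The rest of this section proves the proposition. Fix a $J$-certified event $A$, put $q=\mu(A)$, and let $\varepsilon\le1/2$.

\subsection{Separating the copies one edge at a time}

Number the edges $e_1,\dots,e_m$, and consider tuples $z=(z^1,\dots,z^J)\in\Omega^J$. For $0\le i\le m$, the \emph{$j$th view at level $i$} is the configuration $z^{j,i}$ that agrees with $z^j$ on $e_1,\dots,e_i$ and with $z^1$ on the other edges. At level $0$ all the views equal $z^1$, and at level $m$ they are the $J$ separate copies. Define
\[
H_{\sigma,i}=\bigl\{z\in\Omega^J:\ (d_{z^{j,i}}(a_j,b_j))_{j\le J}\in\mathcal U_\sigma\bigr\}.
\]

We build an undirected graph $\Gamma$, whose vertices we call states.
\begin{itemize}
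\item The \emph{bottom} $B$ consists of the tuples $z$ with $z^1\in A$.
\item For $1\le i\le m$, level $i$ consists of the triples $(\sigma,i,z)$ with $z\in H_{\sigma,i}$. Level $m$ is the \emph{top}.
\item An \emph{exchange at $e_i$} swaps the lengths of $e_i$ in $z^1$ and $z^j$ for some $j$, where $j=1$ is allowed. Suppose that $z'$ arises from $z$ by an exchange at $e_i$. If $i\ge2$, we join $(\sigma,i,z')$ to $(\sigma,i-1,z)$. If $i=1$, we join $(\sigma,1,z')$ to the bottom state $z$. In both cases we require that the two states exist.
\end{itemize}
Every state has at most $\Delta=2Jn^{2J}$ neighbors, and they can be listed in time $N^{O(J)}$. A state with tuple $z$ has weight $\wt=\prod_j\mu(z^j)$. Adjacent states have the same weight, and the bottom has total weight $q$.

\begin{lemma}\label{lem:mass}
The total weight $\mathcal W$ of $\Gamma$ is at most $2mn^{2J}\kappa^Jq$.
\end{lemma}
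\begin{proof}
Fix $\sigma$ and $i$. Let $z\sim\mu^{\otimes J}$, and condition on the lengths of $e_{i+1},\dots,e_m$ in $z^1$. The $J$ views are then independent samples from a product measure $\nu$. This measure agrees with $\mu$ on the first $i$ edges and is deterministic on the others.

Let $G_j$ be the distribution function of $d(a_j,b_j)$ under $\nu$, and put $\ell_j=d_{z^{j,i}}(a_j,b_j)$. By \eqref{eq:diagram},
\[
\one\{z\in H_{\sigma,i}\}\le\nu(A)\prod_{j=1}^J\frac1{G_j(\ell_j)}.
\]
By independence and Lemma~\ref{lem:harmonic}, the conditional expectation of the right side is at most $\kappa^J\nu(A)$. The average of $\nu(A)$ over the conditioning is $q$. Hence $\mu^{\otimes J}(H_{\sigma,i})\le\kappa^Jq$. Summing over $\sigma$ and $i$ and adding the bottom proves the lemma.
\end{proof}

The next lemma adapts the proof of the van den Berg--Kesten inequality. The algorithm never computes the paths that it provides.

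\begin{lemma}\label{lem:paths}
The graph $\Gamma$ contains pairwise vertex-disjoint paths with $m$ edges each, one from each bottom state to the top.
\end{lemma}
\begin{proof}
For $0\le i\le m$, let $H^\circ_{\sigma,i}$ be the set of tuples $z$ for which there are paths $P_j$ from $a_j$ to $b_j$ with two properties:
\begin{itemize}
\item none of the edges $e_{i+1},\dots,e_m$ lies on two of the paths;
\item the lengths of the paths, with $P_j$ measured in $z^{j,i}$, form a vector in $\mathcal U_\sigma$.
\end{itemize}
Since $\mathcal U_\sigma$ is a down-set, $H^\circ_{\sigma,i}\subseteq H_{\sigma,i}$. We construct an injection from $H^\circ_{\sigma,i-1}$ to $H^\circ_{\sigma,i}$ that acts by exchanges at $e=e_i$.

Partition $\Omega^J$ into fibers by fixing the lengths of all the edges other than $e$ in all the copies. Consider a fiber that meets $H^\circ_{\sigma,i-1}$. Within it, membership in $H^\circ_{\sigma,i-1}$ depends only on $z^1_e$. Let $\theta$ be the largest value of $z^1_e$ for which membership holds, and choose witnessing paths for that value. At most one of them uses $e$. Let $j$ be its index, or let $j=1$ if there is none. This index depends only on the fiber.

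On this fiber, swap $z_e^1$ and $z_e^j$. If $z\in H^\circ_{\sigma,i-1}$, then after the swap the length of $e$ in the $j$th view at level $i$ is at most $\theta$. The other witnessing paths avoid $e$. So the same paths show that the new tuple lies in $H^\circ_{\sigma,i}$. The map preserves each fiber and is injective on it, so it is the required injection.

By (C2), every bottom state lies in $H^\circ_{\sigma,0}$ for some $\sigma$. Choose such a $\sigma$ and apply the $m$ injections in turn. This traces a path in $\Gamma$ to the top. Two paths with different diagrams are disjoint by the definition of the states. Two paths with the same diagram are disjoint by injectivity.
\end{proof}

\subsection{A random walk between the levels}

Consider the walk on $\Gamma$ that moves to each neighbor with probability $1/(2\Delta)$ and otherwise stays put. Its transition matrix $P$ is self-adjoint in $\ell^2(\wt)$, with spectrum in $[0,1]$. Let $\tau$ be the first time at which the walk is at the top, and set
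\[
T=\bigl\lceil2m^2\Delta n^{2J}\kappa^J\varepsilon^{-2}\bigr\rceil.
\]

\begin{lemma}\label{lem:hit}
We have $\sum_{y\in B}\wt(y)\Pr_y(\tau>T)\le\varepsilon q$.
\end{lemma}
\begin{proof}
Put $f(y)=\Pr_y(\tau>T)$, and let $Q$ be the restriction of $P$ to the states outside the top. Then $f$ vanishes at the top and equals $Q^T\one$ elsewhere. The spectrum of $Q$ also lies in $[0,1]$, so the spectral theorem gives
\[
\frac1{2\Delta}\sum_{\{y,y'\}\in E(\Gamma)}\wt(y)\bigl(f(y)-f(y')\bigr)^2
=\langle f,(I-Q)f\rangle_{\wt}
\le\mathcal W\max_{0\le\lambda\le1}\lambda^{2T}(1-\lambda)\le\frac{\mathcal W}{2T}.
\]
Apply Cauchy--Schwarz along each path from Lemma~\ref{lem:paths}. The paths are disjoint, the weight is constant along each of them, and $f$ vanishes at their ends. Therefore, by Lemma~\ref{lem:mass},
\[
\sum_{y\in B}\wt(y)f(y)^2\le\frac{m\Delta\mathcal W}{T}\le\varepsilon^2q.
\]
Since $B$ has weight $q$, another application of Cauchy--Schwarz completes the proof.
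\end{proof}

Now start the walk at a top state $y$. Let $\mathcal R$ count the times $t\in\{1,\dots,T\}$ at which the walk is in $B$ and has avoided the top at all the times $1,\dots,t$. Reversing such a trajectory gives one that starts in $B$ and has $\tau=t$. By reversibility and Lemma~\ref{lem:hit},
\begin{equation}\label{eq:reverse}
\sum_{y\text{ in the top}}\wt(y)\,\E_y\mathcal R=\sum_{y\in B}\wt(y)\Pr_y(\tau\le T)\in[(1-\varepsilon)q,\ q].
\end{equation}

\subsection{Proof of Proposition~\ref{prop:certified} and Theorem~\ref{thm:several}}

First use Theorem~\ref{thm:single} to compute a $2$-accurate family for every target $b$, with total failure probability at most $1/20$. Assume that this succeeds. We estimate the left side of \eqref{eq:reverse} by the following experiment.
\begin{enumerate}
\item Choose a diagram $\sigma$ uniformly at random.
\item Draw $z^j\sim\hat\pi_{b_j}$ independently for $j=1,\dots,J$.
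\item If $z\notin H_{\sigma,m}$, return $Y=0$. Otherwise run the walk from $(\sigma,m,z)$ for $T$ steps and return
\[
Y=n^{2J}\,\mathcal R\prod_{j=1}^J\frac{\hat K_{b_j}}{\hat\Phi_{b_j}(z^j)}.
\]
\end{enumerate}
By \eqref{eq:landscape}, the factor that multiplies $\mathcal R$ is the weight of the top state divided by the probability of drawing it. So $\E Y$ equals the left side of \eqref{eq:reverse}.

For $z\in H_{\sigma,m}$, keep only the term $v=a_j$ in $\hat\Phi_{b_j}$ and apply \eqref{eq:diagram} with $\nu=\mu$. This gives
\[
\prod_{j=1}^J\frac1{\hat\Phi_{b_j}(z^j)}\le2^J\prod_{j=1}^JF_{a_j,b_j}\bigl(d_{z^j}(a_j,b_j)\bigr)\le2^Jq.
\]
Since $\hat K_b\le2n\kappa$ and $\mathcal R\le T$, we obtain
\[
0\le Y\le n^{2J}(4n\kappa)^JT\,q.
\]
If $q=0$, the output is exactly $0$. Otherwise $\E Y\ge q/2$. By Chernoff's bound, the average of $N^{O(J)}\varepsilon^{-4}$ independent copies of $Y$ is then within relative error $\varepsilon$ of $\E Y$ with probability at least $19/20$.

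It remains to account for the approximations in the experiment. By Lemma~\ref{lem:improve}(a), all the samples in step 2 can be generated with total variation error at most $1/20$ in all. By Lemma~\ref{lem:improve}(b), with probability at least $19/20$ we can replace every $\hat K_b$ by an estimate with relative error $\varepsilon/J$. This changes each $Y$ by a factor $1+O(\varepsilon)$.

Altogether the output is $(1+O(\varepsilon))q$ with probability at least $4/5$, and the running time is $N^{O(J)}\varepsilon^{-O(1)}$. Rescaling $\varepsilon$ proves Proposition~\ref{prop:certified}. Theorem~\ref{thm:several} follows by Lemma~\ref{lem:certified}. \qed

\section{Conclusions}

Reweighting by one distance and reweighting by the whole distance vector both make a short path likely. Only the second gives a local chain a way to remove that path gradually, since every remaining piece of the path is rewarded by its own term. The contrast between paths and trees that Koehler and Shin found in sparse random graphs thus has a counterpart on every network, and it leads to approximation algorithms for $\#$P-hard problems.

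We leave two questions open. In a directed graph with cycles, two shortest paths with different sources and different targets can meet many times in opposite orders. Lemma~\ref{lem:certified} does not apply to them, and we do not know whether their joint lower tail has an FPRAS. We also do not know whether $k$ terminals with a common source can be handled in time $g(k)(N/\varepsilon)^{O(1)}$ for some function $g$.

\appendix

\section{Barriers and hardness}\label{app}

\subsection{Proof of Proposition~\ref{prop:barrier}}

Let $C$ be the event that all the edges of the first path are finite. By symmetry, $\pi_w(C)\ge\frac12\pi_w\{d_x(s,t)\le r\}$.

Fix the lengths on the second path. The $2^r-1$ corresponding configurations outside $C$ have equal weight. Exactly $r$ of them are adjacent to $C$, each through a single move. Since $M=4r$, formula \eqref{eq:dirichlet} gives
\[
\mathcal E_{\pi_w}(\one_C)\le\frac1{2M}\cdot\frac{r\,\pi_w(\Omega\setminus C)}{2^r-1}=\frac{\pi_w(\Omega\setminus C)}{8(2^r-1)}.
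\]
Dividing by $\Var_{\pi_w}(\one_C)=\pi_w(C)\pi_w(\Omega\setminus C)$ proves the bound. \qed

\subsection{Two standard reductions}

\paragraph{Unboundedly many terminals.}
Take a feasible instance of set cover with $r$ sets and optimum $\mathrm{OPT}$, and put $p=2^{-r-3}$. Join $s$ to each set by an arc that is present with probability $p$. Join each set to its elements by arcs that are always present. The probability that every element is reachable from $s$ lies between $p^{\mathrm{OPT}}$ and $2^rp^{\mathrm{OPT}}$. An approximation within a factor of $2$ therefore determines $\mathrm{OPT}$.

\paragraph{Upper tails.}
This construction is essentially that of Provan and Ball \cite{PB}. Take a bipartite graph with sides $U$ and $U'$. Direct its edges from $U$ to $U'$ and give them length $0$. Add arcs from $s$ to each vertex of $U$ and from each vertex of $U'$ to $t$, with lengths $0$ or $\infty$ chosen uniformly. Then $d(s,t)>0$ exactly when the vertices whose new arcs are finite form an independent set. So the probability of this event is the number of independent sets divided by $2^{|U|+|U'|}$.

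\end{document}
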